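\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}
\newcommand{\bM}{\mathbf M}\newcommand{\val}{\mathsf v}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Vanishing arithmetic Atiyah class over real function fields]
{Hermitian vector bundles with vanishing arithmetic Atiyah class over real function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

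\begin{document}

\begin{abstract}
Bost and K\"unnemann proved that a line bundle on a smooth projective variety over a number field is torsion when its arithmetic Atiyah class vanishes, that is, when it carries an algebraic connection with unitary monodromy. We solve the corresponding problem in every rank over real function fields. An algebraic family of connections on smooth projective varieties which is unitary along a real algebraic arc has constant monodromy along that arc, and comes from a unitary flat bundle on the total space over a curve. The varieties are allowed to vary and to degenerate.

It follows that, on almost every real or complex curve of genus $g$, a hermitian vector bundle of rank less than $\sqrt{g+1}$ with vanishing arithmetic Atiyah class has finite monodromy. Over number fields, we deduce that unitary algebraic connections of any rank are sparse.

The proof combines Hodge theory on unitary character varieties with a non-abelian form of Riemann's bilinear inequality, derived from a symbol on $K_2$.
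\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\noindent{\bf 0.1.}
Let $X$ be a smooth projective variety over a subfield $K$ of $\C$, and let $E$ be a vector bundle on $X$ with a hermitian metric over $X(\C)$. The arithmetic Atiyah class of Bost and K\"unnemann \cite{BK} vanishes exactly when the $(1,0)$-part of the Chern connection is an algebraic connection defined over $K$. The curvature is then skew-hermitian and of type $(2,0)$, hence zero. To describe the bundles with vanishing arithmetic Atiyah class is therefore to describe the \emph{connections over $K$ with unitary monodromy}. We use the notion only in this concrete form. On a curve, the problem is to decide when the Narasimhan--Seshadri connection of a polystable bundle of degree zero is algebraic over the field of definition of the bundle.

Extending work of Bertrand \cite{Be}, Bost and K\"unnemann settle the case of line bundles over number fields: such a connection has finite monodromy \cite[\S3.2]{BK}. They also prove a geometric counterpart for line bundles on a variety fibered over a curve \cite[\S4.1]{BK}. Their arguments rest on the Picard variety, the theorem of Schneider--Lang, and the Hodge index theorem for divisors.

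\medskip
\noindent{\bf 0.2.}
In higher rank the monodromy need not be finite. A hypergeometric equation with rational exponents, of differences $1/2$, $1/3$, $2/7$, corresponds to a spherical triangle outside Schwarz's list. On a covering that kills its local monodromies, it defines a unitary connection of rank two with infinite monodromy on a projective curve over a number field.

What one may still expect is that unitary algebraic connections do not move. We prove this here. We replace the number field by the function field of a real curve $T$, and its embedding by an arc of $T(\R)$. When $T$ is defined over $\Q$, the transcendental points of the arc are indeed embeddings of $\Q(T)$ in $\R$. Our main result, Theorem \ref{main}, is the following.

\smallskip
\noindent\emph{Let $X\to T$ be a smooth projective morphism to a complex algebraic curve, and $(E,\nabla)$ a vector bundle on $X$ with an integrable relative connection. If the monodromy of $\nabla_t$ is unitary for all $t$ in some real algebraic arc of $T(\C)$, then, over a dense Zariski open subset of $T$, the connection $\nabla$ is induced by a unitary flat connection on the total space.}
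\smallskip

This is a theorem of Ax--Lindemann type. In the relative de Rham moduli space, a connected semialgebraic subset of the unitary locus lies in one leaf of the isomonodromy foliation. The statement is global in nature, since any real analytic arc of unitary representations may be complexified to a holomorphic family over a disc. Projectivity is needed too, as the connections $d+\lambda\,dx/x$, $\lambda\in\R$, show.

\medskip
\noindent{\bf 0.3.}
We draw two consequences. First, with a theorem of Landesman and Litt, we recover the conclusion of Bost and K\"unnemann, finite monodromy, in all ranks $r<\sqrt{g+1}$ on almost every real or complex curve of genus $g$ (Corollary \ref{curves}). Second, on any smooth projective variety over $\ol\Q$, there are only $O(H^\varepsilon)$ unitary connections of given rank, bounded degree, and height at most $H$. A similar bound holds in families (Corollary \ref{count}).

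The full analogue of \cite[\S3.3]{BK} over a number field would be the finiteness of the set of unitary connections of given rank. We do not prove it.

\medskip
\noindent{\bf 0.4.}
The transcendence of the Riemann--Hilbert correspondence in higher rank was put forward by Simpson \cite{Si1}. In rank one, Corvaja, Masser and Zannier \cite{CMZ} study the intersection of algebraic curves with the maximal compact subgroup of an additive extension of an elliptic curve. In rank two, Eremenko \cite{Er}, for four points on the sphere, and Tan \cite{Ta}, in general, show that only finitely many Fuchsian equations with given singularities and exponents on a fixed Riemann surface are unitary. The recently announced results on periods \cite{OA} concern the cohomology of algebraic varieties, and are not used here. We know of no earlier result that covers arbitrary rank and varying varieties.

Several ideas in the proof have predecessors. Pairing a connection with its complex conjugate is the device of \cite[\S3.1]{BK}. The argument of Section 2 adapts the proof of semisimplicity for variations of Hodge structure \cite{Sc}; compare Filip's version in Teichm\"uller dynamics \cite{Fi}. Lam and Litt \cite{LaL} use constancy of the energy to bound orbits in character varieties. The $K_2$-class of a surface group representation and its tropical limit appear in the work of Fock and Goncharov \cite{FG}, and the interpretation of WKB asymptotics as maps to buildings is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. The passage from isomonodromy to finite monodromy on a generic curve follows the pattern of \cite{PSW}.

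\medskip
\noindent{\bf 0.5.}
In Section 1 we state the theorem and derive its corollaries. We then reduce it to a statement about two families of curves with opposite orientations and the same monodromy. The fundamental group of the base acts on the Zariski closure $M$ of the resulting set of characters.

In Section 2 we show that this action preserves the Hodge metric on the unitary points of $M$. In Section 3 we deduce that it preserves the energy of all irreducible points of $M$. Section 4 excludes exponential growth of the monodromy at the punctures of the base: the area of the spectral curve which governs this growth is a topological invariant, and changes sign with the orientation. Liouville's theorem then concludes the proof. The cocycle that measures this area is constructed in Appendix A.

\section{Algebraic families of unitary connections}

\subsection{The main theorem}

\subsubsection{Notation}
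Varieties are over $\C$ unless otherwise stated. Semialgebraic sets are defined by means of the real and imaginary parts of the coordinates.

A \emph{family of connections} over a variety $S$ consists of a smooth projective morphism $X\to S$ with connected fibers, a vector bundle $E$ of rank $r$ on $X$, and an integrable connection $\nabla:E\to E\otimes\Omega^1_{X/S}$. We denote by $\rho_s$ the monodromy representation on $X_s$, and by $u(s)$ its character. Locally on $S(\C)$ the groups $\pi_1(X_s)$ are identified up to conjugation, and $u$ is a holomorphic map to the character variety.

A representation is \emph{unitary} if it is conjugate into $\mathrm U(r)$. The characters of such representations are called unitary. They form a compact semialgebraic set.

\begin{theorem}\label{main}
For a family of connections over a smooth connected curve $T$, the following conditions are equivalent.

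{\bf UA1} There is an infinite semialgebraic subset $I$ of $T(\C)$ such that $\rho_t$ is unitary for every $t\in I$.

{\bf UA2} The character $u$ is locally constant, and $\rho_t$ is unitary for all but finitely many $t$.

{\bf UA3} Over a dense Zariski open subset of $T$, the connection $\nabla$ is induced by an integrable algebraic connection $E\to E\otimes\Omega^1_{X/\C}$ with unitary monodromy.

Moreover, $u$ is locally constant as soon as the character $u(t)$ is unitary for all $t$ in an infinite semialgebraic set.
\end{theorem}

\subsection{Variants and complements}

We first derive the consequences announced in the introduction.

\begin{corollary}\label{semialg}
Consider a family of connections over a variety $S$. If $u$ is unitary on a semialgebraic subset $Z$ of $S(\C)$, then it is locally constant on $Z$.
\end{corollary}

\begin{proof}
The set $Z$ is locally connected by semialgebraic paths. Such a path is a finite union of arcs, each contained in a complex algebraic curve of $S$. Apply Theorem \ref{main} to the smooth loci of these curves, and use the continuity of $u$.
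\end{proof}

Below, ``almost every'' means outside a meagre set of measure zero.

\begin{corollary}\label{generic}
Let $B$ be a smooth geometrically connected variety over $\Q$, and $X\to B_{\ol\Q}$ a smooth projective morphism with connected fibers. For $b\in B(\R)$, let $K_b$ be the algebraic closure of $\Q(b)$ in $\C$. For almost every $b\in B(\R)$, the character of any unitary connection on $X_b$ defined over $K_b$ has a finite orbit under $\pi_1(B(\C),b)$.
\end{corollary}

\begin{proof}
Almost every $b$ is generic over $\Q$. A connection over $K_b$ then spreads out to a family of connections over a connected \'etale $B_{\ol\Q}$-scheme $B'$, with a point $b'$ above $b$. There are countably many such families.

For each of them, let $B'_0$ be the preimage of $B(\R)$ in $B'(\C)$. The locus in $B'_0$ where $u$ is unitary is closed and semianalytic, so its boundary is nowhere dense and of measure zero. Discard the images of all these boundaries. Then $b'$ is an interior point of the unitary locus, and by Corollary \ref{semialg}, $u$ is constant near $b'$ in $B'_0$.

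Since $B'_0$ is totally real of maximal dimension, $u$ is locally constant on $B'(\C)$. Thus $u(b')$ is fixed by the image of $\pi_1(B'(\C))$, which has finite index in $\pi_1(B(\C))$.
\end{proof}

Let $\mathcal H_g$ be the $\Q$-scheme of smooth tricanonically embedded curves of genus $g\ge2$.

\begin{corollary}\label{curves}
The following holds for almost every $b\in\mathcal H_g(\R)$, and for almost every $b\in\mathcal H_g(\C)$. Let $K$ be the algebraic closure of the field generated by the real and imaginary parts of the coordinates of $b$. Then a unitary connection of rank $r<\sqrt{g+1}$ on the curve $X_b$ is defined over $K$ if and only if its monodromy is finite.
\end{corollary}

\begin{proof}
Apply Corollary \ref{generic} with $B=\mathcal H_g$, or with the Weil restriction of $\mathcal H_g$ from $\Q(i)$ to $\Q$. In both cases $\pi_1(B(\C))$ surjects onto the mapping class group. Landesman and Litt \cite[Theorem 1.2.1]{LL} prove that a representation of a surface group of genus $g$, of rank $r<\sqrt{g+1}$, has finite image if its conjugacy class has a finite orbit under the mapping class group. This gives one implication. The other holds because finite \'etale coverings of $X_b$ are defined over $K$.
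\end{proof}

\begin{corollary}\label{count}
Fix $d\ge1$ and $\varepsilon>0$. Heights are multiplicative Weil heights.

{\rm(i)} Let $X$ be a smooth projective variety over $\ol\Q$, and fix a projective embedding over $\ol\Q$ of the moduli space $M_{\rm dR}(X,r)$ of semisimple integrable connections of rank $r$. Its unitary points of degree at most $d$ and height at most $H$ are $O(H^\varepsilon)$ in number.

{\rm(ii)} Consider a family of connections over a $\ol\Q$-variety $S\subset\mathbb A^N$, and a compact contractible semialgebraic set $C\subset S(\C)$. The unitary representations $\rho_s$, for $s\in C$ of degree at most $d$ and height at most $H$, fall into $O(H^\varepsilon)$ isomorphism classes.
\end{corollary}

\begin{proof}
In both cases the locus $Z$ of unitary characters is compact and subanalytic. By Pila's form of the Pila--Wilkie theorem \cite[Theorem 3.6]{Pi}, the points in question lie in $O(H^\varepsilon)$ blocks contained in $Z$. Any two points of a block are joined in it by a semialgebraic path. So (ii) follows from Corollary \ref{semialg}.

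For (i), Simpson's scheme of framed connections carries a universal family and surjects onto $M_{\rm dR}(X,r)$ \cite{Si2}. A semialgebraic path lifts piecewise to this scheme. By Corollary \ref{semialg}, every block is therefore a point.
\end{proof}

\subsection{Reduction to two families of curves}

\subsubsection{}
Clearly {\bf UA3} implies {\bf UA1}.

Assume {\bf UA2}, and shrink $T$ so that it is affine and all $\rho_t$ are unitary. Then $\pi_1(T)$ is free, and $\pi_1(X)=\pi_1(X_t)\rtimes\pi_1(T)$. Each free generator transforms $\rho_t$ into a unitary representation with the same character, hence into a unitarily conjugate one. So $\rho_t$ extends to a unitary representation of $\pi_1(X)$. By \cite{De}, this is the monodromy of an algebraic connection $(E',\nabla')$.

The two connections are isomorphic on every fiber. After shrinking $T$, the fiberwise horizontal maps $E'\to E$ form a vector bundle on $T$, compatibly with base change. A local section that is an isomorphism on one fiber is an isomorphism over a Zariski neighborhood. This proves {\bf UA3}.

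After a finite base change and shrinking, $(E,\nabla)$ has a filtration by horizontal subbundles whose graded pieces are irreducible on every fiber. Indeed, we may spread out a Jordan--H\"older filtration of the geometric generic fiber, and reducibility is a closed condition by the properness of Quot schemes. The splitting of this filtration on a fiber is a constructible condition. So if $\rho_t$ is semisimple for infinitely many $t$, it is semisimple for all but finitely many. Consequently the last assertion of Theorem \ref{main} shows that {\bf UA1} implies {\bf UA2}, and only that assertion remains to be proved.

\subsubsection{}\label{setting}
Replace $X$ by a complete intersection curve of high degree in the generic fiber of $X\times\mathbb P^2$, and shrink $T$. By the Lefschetz theorem, its fundamental group surjects onto that of the fiber. So we may assume that the fibers are curves of genus at least $2$. Passing to the graded pieces above, we may also assume that every $\rho_t$ is irreducible.

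Choose a real analytic arc in $I$ that lies on a real algebraic curve. The points $(t,\bar t)$, for $t$ in this arc, lie on a complex algebraic curve in $T\times\ol T$. Pull back $(X,E)$ to this curve by the first projection, and the conjugate dual family $(\ol X,\ol E^\vee)$ by the second. A unitary representation is isomorphic to its conjugate dual. Hence the two families have the same character along the arc, and therefore along all paths, by analytic continuation.

After shrinking and renaming, we reach the following situation. Here $\Sigma$ is a closed surface of genus at least $2$, $\Pi=\pi_1(\Sigma)$, and $\bM$ is the variety of $\GL_r(\C)$-characters of $\Pi$.

\begin{enumerate}
\item[(a)] $T$ is a smooth connected affine curve, $\wt T$ is its universal covering, with group $\Gamma$, and $I\subset\wt T$ is a real analytic arc.
\item[(b)] $X\to T$ and $Y\to T$ are families of smooth projective curves, marked by $\Sigma$ over $\wt T$. For $t\in I$, the marked Riemann surfaces $X_t$ and $Y_t$ are complex conjugate.
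\item[(c)] $E$ and $F$ are vector bundles of rank $r$ with relative connections on $X$ and $Y$. For $t\in\wt T$, their monodromies are irreducible and have the same character $u(t)\in\bM$. This character is unitary for $t\in I$.
\end{enumerate}

Theorem \ref{main} is thus a consequence of the next statement, whose proof occupies the rest of the paper.

\begin{theorem}\label{two}
Under the assumptions {\rm(a)--(c)}, the map $u:\wt T\to\bM$ is constant.
\end{theorem}

\section{The Hodge metric on unitary characters}

\subsection{Families of curves near a puncture}\label{punct}

Fix $t_0\in I$. At a puncture of $T$, we denote a local coordinate by $t$ as well, and put $L=\log(1/|t|)$. We shall repeatedly use Liouville's theorem in the following form.

\smallskip
\noindent{\bf(L)} \emph{A subharmonic function on $T$ which is bounded above by $o(L)$ at every puncture is constant.}
\smallskip

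Such a bound may be checked after a ramified local base change. After such a base change, $X$ has a regular semistable model. We denote its special fiber by $X_0$ and its relative dualizing sheaf by $\omega$.

Near a node, the model has equation $xy=t$, and $\omega$ is generated by $dx/x$. After rescaling the coordinates, we call the annulus $\{|x|,|y|\le1\}$ of $X_t$ a \emph{neck}. For the metric $|dx/x|$, it is a cylinder of circumference $2\pi$ and length $L$.

Let $t$ tend to $0$ in a sector of bounded angle, lifted to $\wt T$. The marking $\Sigma\to X_t$ may be chosen to send fixed disjoint collars onto the necks, to be $O(L)$-quasiconformal on the collars, and to be uniformly quasiconformal elsewhere. The cores of the collars are the \emph{vanishing cycles}. All this applies to $Y$ too.

\subsection{An invariant manifold of finite volume}

\subsubsection{}
Let $M$ be the Zariski closure of $u(\wt T)$ in $\bM$. It is irreducible, and it is also the Zariski closure of $u(I)$. The two markings define homomorphisms $\mu_X,\mu_Y:\Gamma\to\mathrm{Out}(\Pi)$, and
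\[
u(\gamma t)=\mu_X(\gamma)u(t)=\mu_Y(\gamma)u(t).
\]
Hence \emph{both actions of $\Gamma$ preserve $M$, and they coincide on $M$.}

The irreducible characters form a complex manifold $\bM^{\rm irr}$, with tangent spaces $H^1(\Sigma,\mathrm{End}\,\rho)$ \cite{Go}. We identify an irreducible representation with its character. The unitary points of $\bM^{\rm irr}$ form an open subset of the fixed locus of the antiholomorphic involution $\rho\mapsto\bar\rho^\vee$. Indeed, a fixed point preserves a nondegenerate hermitian form, unique up to a scalar, and definiteness is an open condition.

This involution fixes $u(I)$, so it preserves $M$. Let $M^\circ$ be the set of smooth points of $M$ that lie in $\bM^{\rm irr}$, and let $U$ be the set of unitary points of $M^\circ$. Then $U$ is non-empty, semialgebraic and $\Gamma$-invariant. It is a totally real analytic submanifold of $M^\circ$ of maximal dimension.

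\subsubsection{}
For $\rho\in U$, put
\[
W_\rho:=T_\rho U\ \subset\ V_\rho:=H^1(\Sigma,\mathfrak u(r)_{\mathrm{Ad}\,\rho}).
\]
For $t\in\wt T$, the \emph{Hodge metric} $h^X_t$ on $V_\rho$ is given by the least $L^2$-norm on $X_t$ of a closed form representing a class. It is real analytic in $(t,\rho)$ and induces a Riemannian metric on $U$. Each $\gamma\in\Gamma$ is an isometry from $(U,h^X_t)$ to $(U,h^X_{\gamma t})$. We define $h^Y_t$ in the same way.

A $\kappa$-quasiconformal change of complex structure alters squared $L^2$-norms of $1$-forms by a factor of at most $\kappa$. So these metrics vary continuously with $t$, uniformly in $\rho$. Moreover, in a sector as in \ref{punct},
\begin{equation}\label{qc}
(CL)^{-1}h^X_{t_0}\le h^X_t\le CL\,h^X_{t_0},
\end{equation}
with $C$ independent of $\rho$, and likewise for $Y$.

\begin{lemma}\label{vol}
The volume of $(U,h^X_t)$ is finite.
\end{lemma}

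\begin{proof}
Choose a semialgebraic section over $U$ of the map from $\mathrm{Hom}(\Pi,\mathrm U(r))$ to $\bM$. It is analytic outside a subset of smaller dimension. Its image is a bounded semialgebraic set of dimension $\dim U$, and so has finite volume in that dimension.

It remains to bound the Hodge norm of the class of a first-order deformation $\dot\rho$ by $C|\dot\rho|$, uniformly in $\rho$. Describe the flat bundles on a fixed good covering of $\Sigma$, with transition functions given by fixed words in the generators of $\Pi$. A partition of unity turns the \v{C}ech cocycle of $\dot\rho$ into a closed form satisfying this bound.
\end{proof}

\subsection{Constancy of the Hodge metric}

\begin{proposition}\label{isom}
The metrics $h^X_t$ and $h^Y_t$ on $U$ coincide and do not depend on $t$. In particular, $\Gamma$ acts on $U$ by isometries.
\end{proposition}

\begin{proof}
Fix $\rho\in U$, and write $h=h^X$. The curves $X_t$ define on $V_\rho$ a polarized real variation of Hodge structure of weight one over $\wt T$. Its period map to the Siegel space is holomorphic, and the Siegel space is totally geodesic in the symmetric space of Euclidean metrics on $V_\rho$. Hence $t\mapsto h_t$ is a harmonic map. In a local coordinate $t=t_1+it_2$, this reads
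\begin{equation}\label{harm}
\Delta h=\sum_{j=1,2}(\partial_jh)\,h^{-1}(\partial_jh).
\end{equation}

Let $J$ act by $i$ on $H^{1,0}$ and by $-i$ on $H^{0,1}$. Then $h^{-1}dh=J^{-1}dJ$. Since $H^{0,1}$ varies antiholomorphically, $\partial J/\partial t$ vanishes on $H^{0,1}$. It also anticommutes with $J$. Therefore
\begin{equation}\label{type}
h^{-1}\frac{\partial h}{\partial t}\,(V_\rho\otimes\C)\subset H^{0,1}(X_t,\mathrm{End}\,\rho).
\end{equation}

\emph{The volume of $U$.} At a given $t$, choose an orthonormal basis of $V_\rho$ that begins with a basis of $W=W_\rho$, and write
\[
\partial_jh=\begin{pmatrix}a_j&b_j\\ {}^t b_j&c_j\end{pmatrix}.
\]
By \eqref{harm}, the restriction $h_W$ of $h$ to $W$ satisfies
\begin{equation}\label{logdet}
\Delta\log\det h_W=\sum_j\tr(a_j^2+b_j\,{}^tb_j)-\sum_j\tr a_j^2=\sum_j|b_j|^2 .
\end{equation}
So the density $\delta_\rho(t)$ of the volume form of $(U,h_t)$ with respect to that of $(U,h_{t_0})$ is logarithmically subharmonic in $t$. The same is then true of its integral $\mathrm{vol}(U,h_t)$.

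This volume is finite and $\Gamma$-invariant, and by \eqref{qc} its logarithm is $O(\log L)$ at the punctures. By {\bf(L)} it is constant. The mean value inequalities for the subharmonic functions $\delta_\rho$ are thus equalities for almost every $\rho$, and by continuity for every $\rho$. Hence
\[
0=\Delta\delta_\rho=\delta_\rho\,\bigl(\Delta\log\delta_\rho+|d\log\delta_\rho|^2\bigr),
\]
and \eqref{logdet} gives $b_j=0$. In other words, $h^{-1}dh$ preserves $W$ and restricts to $h_W^{-1}dh_W$. It follows that $h_W$ also satisfies \eqref{harm}. The same conclusions hold for $Y$.

\emph{The distance between the two metrics.} The maps $h^X_W$ and $h^Y_W$ are harmonic, with values in the symmetric space of metrics on $W$. This space has nonpositive curvature, so their distance is subharmonic in $t$.

Consider the supremum of this distance over $\rho\in U$. It vanishes on $I$, because conjugate Riemann surfaces define the same $L^2$-norms. By quasiconformal comparison, it is finite and continuous, hence subharmonic. It is $\Gamma$-invariant, because the two actions of $\Gamma$ on $U$ coincide. It is $O(\log L)$ at the punctures by \eqref{qc}. By {\bf(L)} it is zero, so $h^X_W=h^Y_W$ on $\wt T$.

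\emph{Hodge types along $I$.} For $t\in I$, we have $H^{0,1}(Y_t,\mathrm{End}\,\rho)=H^{1,0}(X_t,\mathrm{End}\,\rho)$. By \eqref{type}, applied to $X$ and to $Y$, the image of $h_W^{-1}\partial h_W/\partial t$ is both of type $(0,1)$ and of type $(1,0)$ on $X_t$. So $dh_W=0$ at every point of $I$. The real analytic solution $h_W$ of \eqref{harm} then has the same Cauchy data along $I$ as a constant solution. It is therefore constant.
\end{proof}

\begin{corollary}\label{elliptic}
Let $\alpha\in\Pi$ represent a vanishing cycle of $X$ or of $Y$. There is a polynomial $p$, with simple roots of absolute value $1$, such that $p(\rho(\alpha))=0$ for every irreducible $\rho\in M$.
\end{corollary}

\begin{proof}
Let $\rho\in U$ and $w\in W_\rho$, and let $\beta$ be the harmonic representative of $w$ on $X_t$ (or $Y_t$). The derivative of $\tr\rho(\alpha^j)$ along $w$ is bounded by $C_j\int_{\alpha'}|\beta|$, for any circle $\alpha'$ of the corresponding neck. Averaging over these circles and using the Cauchy--Schwarz inequality, we obtain the bound $C_j'L^{-1/2}h_t(w,w)^{1/2}$. By Proposition \ref{isom}, this tends to $0$ with $t$.

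So the characteristic polynomial of $\rho(\alpha)$ is locally constant on $U$, and hence constant on $M$. Let $p$ be its squarefree part. For any $a\in\Pi$, the regular function $\tr\bigl(p(\rho(\alpha))\rho(a)\bigr)$ vanishes on $U$, and hence on $M$. When $\rho$ is irreducible, the $\rho(a)$ span the matrix algebra, so $p(\rho(\alpha))=0$.
\end{proof}

\section{The energy of irreducible characters}

\subsection{Definition and basic properties}

For $t\in\wt T$ and $\rho\in\bM^{\rm irr}$, let
\[
e_t(\rho):=\inf_m\int_{X_t}|m^{-1}\nabla m|^2,
\]
where $m$ runs over the hermitian metrics on the flat bundle defined by $\rho$. The integral depends only on the conformal structure of $X_t$, and $e_{\gamma t}(\mu_X(\gamma)\rho)=e_t(\rho)$. We need three facts.

\smallskip
{\bf E1} \emph{The function $e$ is smooth in $(t,\rho)$ and real analytic in $\rho$.} The infimum is attained at a harmonic metric, unique up to a scalar \cite{Co}. By irreducibility, the linearized equation is invertible modulo scalars, and the implicit function theorem applies.

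{\bf E2} \emph{For each $\rho$, the function $t\mapsto e_t(\rho)$ is subharmonic.} This is Toledo's theorem that the energy is plurisubharmonic on Teichm\"uller space \cite{To}. See \cite{Ts} for its formulation for irreducible representations in $\GL_r(\C)$.

{\bf E3} \emph{For $a\in\Pi$, we have $\log|\tr\rho(a)|\le\log r+C_a\,e_{t_0}(\rho)^{1/2}$.} Indeed, the logarithm of the spectral radius of $\rho(a)$ is at most the integral of $|m^{-1}\nabla m|$ along any loop in the class of $a$. It suffices to average over an immersed annulus of such loops.

\subsection{Constancy of the energy}

We now pass from the unitary points of $M$ to its complex points.

\begin{lemma}\label{measure}
There is a finite $\Gamma$-invariant positive measure $\nu$ on $M^\circ$ whose support is compact and has non-empty interior.
\end{lemma}

\begin{proof}
Give $U$ the invariant metric of Proposition \ref{isom}. Let $B$ be an open ball in $U$, so small that the concentric ball $3B$ of triple radius is relatively compact. By Lemma \ref{vol}, a maximal family of pairwise disjoint translates $\gamma_iB$ is finite. Any translate of $B$ meets some $\gamma_iB$, and so lies in $\gamma_i(3B)$. Thus the invariant open set $O=\Gamma B$ is relatively compact in $U$.

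The metric is real analytic. So there is $\varepsilon>0$ such that, for $\rho$ near $\ol O$, the Riemannian exponential map $\exp_\rho$ extends holomorphically to the ball of radius $2\varepsilon$ in $W_\rho\otimes\C$, with values in $M^\circ$. By analytic continuation, these extensions commute with $\Gamma$.

The map $(\rho,w)\mapsto\exp_\rho(iw)$, defined for $\rho\in O$ and $w\in W_\rho$ with $|w|\le\varepsilon$, is therefore equivariant. It is a local diffeomorphism to $M^\circ$ along the zero section. Let $\nu$ be the image under this map of the Riemannian measure on the ball bundle.
\end{proof}

\begin{proposition}\label{energy}
For every irreducible $\rho\in M$, the energy $e_t(\rho)$ does not depend on $t$.
\end{proposition}

\begin{proof}
The function $\psi(t)=\int e_t(\rho)^2\,d\nu(\rho)$ is $\Gamma$-invariant, and it is subharmonic by {\bf E2}. We claim that it is bounded at the punctures.

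Represent the support of $\nu$ by a compact set of homomorphisms $\rho$. For a vanishing cycle $\alpha$, Corollary \ref{elliptic} shows that the spectral projectors of $\rho(\alpha)$ are fixed polynomials $p_j(\rho(\alpha))$. It also shows that the metric $\sum_j|p_j(\rho(\alpha))v|^2$ is invariant under $\rho(\alpha)$. By a partition of unity on $\Sigma$, we obtain metrics $m_\rho$ which are parallel on the collars, and for which $m_\rho^{-1}\nabla m_\rho$ is bounded uniformly in $\rho$. The markings are uniformly quasiconformal outside the collars, so the energy of $m_\rho$ on $X_t$ is bounded. This proves the claim.

By {\bf(L)}, $\psi$ is constant. Hence
\[
0=\Delta\psi=2\int\bigl(e\,\Delta_te+|d_te|^2\bigr)\,d\nu ,
\]
and $e_t=e_{t_0}$ on the support of $\nu$. By {\bf E1}, this equality extends to the connected manifold $M^\circ$, and then by continuity to $M\cap\bM^{\rm irr}$.
\end{proof}

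\section{A non-abelian bilinear relation}

In \ref{leading} and \ref{bil} we work at one puncture of $T$, with the notation of \ref{punct}.

\subsection{The leading term of a family of connections}\label{leading}

\begin{lemma}\label{lattice}
After a ramified base change, there are an integer $k\ge0$, regular semistable models of $X$ and $Y$, and locally free extensions of $E$ and $F$, with the following properties.

{\rm(i)} The operator $t^k\nabla$ maps $E$ to $E\otimes\omega$, and $F$ to $F\otimes\omega$.

{\rm(ii)} If $k>0$, at least one of the Higgs fields $\Phi_X$, $\Phi_Y$ induced by $t^k\nabla$ on the special fibers is not nilpotent.
\end{lemma}

\begin{proof}
Start from semistable models of both families. At the generic point of a component of a special fiber, let $\partial$ be a generator of $\omega^\vee$. Choose a cyclic vector $s$ over the function field, so that
\[
\nabla_\partial^rs+a_1\nabla_\partial^{r-1}s+\dots+a_rs=0,
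\]
and put $\lambda=\max\bigl(0,\max_j(-\mathrm{ord}(a_j)/j)\bigr)$. After a base change of degree $r!$, these numbers are integers. Let $k$ be the largest of them, over all components of both special fibers.

The lattice with basis $(t^k\nabla_\partial)^js$, $0\le j<r$, is stable under $t^k\nabla_\partial$. For $k>0$, this operator reduces modulo $t$ to the companion matrix of the $t^{kj}a_j$. That matrix is not nilpotent on a component where $\lambda=k$.

These lattices define reflexive extensions of $E$ and $F$ to the base-changed models, which are normal surfaces. They satisfy (i), since this may be checked in codimension one. The sheaf $\omega$ pulls back to the relative dualizing sheaf of the minimal resolution, which is semistable. By the Leibniz rule, the double duals of the pullbacks of $E$ and $F$ still satisfy (i), and they satisfy (ii). Being reflexive on a regular surface, they are locally free.
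\end{proof}

\begin{lemma}\label{nilp}
If $k>0$, the residues of $\Phi_X$ and $\Phi_Y$ at the nodes are nilpotent.
\end{lemma}

\begin{proof}
In a frame near a node, write $\nabla=d+t^{-k}A(x,y)\,dx/x$. Suppose that $N=A(0,0)$ is not nilpotent. Let $t^{-k}=R\zeta$ with $R\to+\infty$, where $\zeta$ is chosen so that $B=-i\zeta N$ has an eigenvalue of positive real part. On the circle $x=|t|^{1/2}e^{is}$, horizontal sections satisfy a periodic equation $v'(s)=R(B+o(1))v(s)$.

Take $c>0$ small, and not the real part of an eigenvalue of $B$. By Lyapunov's lemma, there is a hermitian form $q$ which takes some positive values and satisfies $2\Re q(v,(B-c)v)\ge|v|^2$. For large $R$ we get $\frac{d}{ds}q(v,v)\ge2cR\,q(v,v)$. So some solution grows exponentially in $s$. This contradicts Corollary \ref{elliptic}.
\end{proof}

\subsection{The area of the spectral curve}\label{bil}

\subsubsection{}
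Assume that $k>0$. For a matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_r$, put
\[
Q(A):=\sum_j|\lambda_j|^2+\Bigl|\sum_j\lambda_j\Bigr|^2 .
\]
If $\Phi=A\,dx$ in a local coordinate, then $Q(\Phi):=Q(A)\,d\Re x\,d\Im x$ is a well-defined positive measure on $X_0$. It is zero only if $\Phi$ is nilpotent.

Let $D=\{|\zeta-1|<1/2\}$. For $\zeta\in D$ and large integers $n$, put $t_n(\zeta)=(n\zeta)^{-1/k}$. These points lie in a sector, which we lift to $\wt T$ once and for all.

We use the objects that Appendix A attaches to $D$. These are the ring $\cR$ of sequences of holomorphic functions on $D$ of size $e^{O(n)}$, a pseudo-distance $d$ on $\GL_r(\cR)$, an invariant $2$-cocycle $c$ with values in $1$-forms on $D$, and the associated area $\cA$ of loops. We put $\vartheta=\Im\zeta\;d\Re\zeta-\Re\zeta\;d\Im\zeta$.

\begin{theorem}\label{bilinear}
Let $(E,\nabla)$ be a family of connections on a regular semistable family of curves $X$ over a disc. Assume that $t^k\nabla$ maps $E$ to $E\otimes\omega$, with $k>0$, and that its reduction $\Phi$ has nilpotent residues at the nodes. Then the monodromy representations at $t=t_n(\zeta)$ define a homomorphism $\varrho:\Pi\to\GL_r(\cR)$, and
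\[
\langle\varrho^*c,[\Sigma]\rangle=\Bigl(\int_{X_0}Q(\Phi)\Bigr)\,\vartheta ,
\]
where $\Sigma$ is oriented by the complex structure of $X_t$.
\end{theorem}

For $\nabla=d+t^{-1}\phi$ on a fixed curve, this is Riemann's formula $\frac i2\int\phi\wedge\bar\phi=\sum_j\Im(\bar A_jB_j)$, where $A_j$, $B_j$ are the periods of $\phi$ in a symplectic basis.

\begin{proof}
We begin with an estimate. Let $N$ be a fixed nilpotent matrix, and suppose that $A=N+O(\delta)$ along a path of length $l$, with $0<\delta\le1$. Then the transport matrix $Z$ of the equation $t^kv'=-Av$ along this path satisfies
\begin{equation}\label{gronwall}
\log\|Z^{\pm1}\|\le C\bigl(|t|^{-k}\delta^{1/r}\,l+\log(1/\delta)+1\bigr).
\end{equation}
To see this, make $N$ strictly triangular, and conjugate by a diagonal matrix of powers of $\delta^{1/r}$, so that $A$ becomes $O(\delta^{1/r})$. Then apply Gronwall's lemma.

\emph{An equivariant map.} For small $\varepsilon>0$, let $X_0^\varepsilon$ be the complement in $X_0$ of the neighborhoods $\{|x|,|y|<\varepsilon\}$ of the nodes. We view it as a subsurface of $\Sigma$ whose complement is a union of annuli. For each $x\in X_0^\varepsilon$, choose a germ of holomorphic section $x(t)$ through $x$, and a frame of $E$ along it. Fix a base point $o$ away from the necks.

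A point $\tilde x$ above $x$ in the universal covering $\wt\Sigma$ defines a homotopy class of paths from $x(t)$ to $o(t)$. Let $f(\tilde x)$ be the sequence of matrices of parallel transport along this class, at $t=t_n(\zeta)$. Its terms are holomorphic in $\zeta$.

Along a path of length $l$ in $X_0^\varepsilon$, the logarithmic norms of the transport and of its inverse are at most $C_\varepsilon nl+o(n)$. Now cross a neck from $x=\varepsilon$ to $y=\varepsilon$, along a path that is straight in the coordinate $\log x$. Cut this path into $O(L)$ pieces of bounded length, and apply \eqref{gronwall} on each with $\delta$ comparable to $\max(|x|,|y|)$. The total is $O(n\varepsilon^{1/r}+L^2)$, and $L=O(\log n)$.

Therefore $f$ takes its values in $\GL_r(\cR)$. The monodromy $\varrho(\gamma)=f(\gamma\tilde o)$ is a homomorphism to $\GL_r(\cR)$, and $f$ is $\varrho$-equivariant. The map $f$ is locally Lipschitz for $d$ above $X_0^\varepsilon$. The images of the two ends of a crossing path are at distance $O(\varepsilon^{1/r})$. By \eqref{gronwall} again, one turn along a boundary circle of $X_0^\varepsilon$ has an image of length $O(\varepsilon^{1/r})$. Other choices of sections and frames at $x$ move $f(\tilde x)$ by a distance zero.

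\emph{Decomposition into cells.} Cut $X_0^\varepsilon$ into smooth quadrilaterals, and cut each complementary annulus along its crossing path. Then $\langle\varrho^*c,[\Sigma]\rangle$ is the sum of the areas of the images under $f$ of the boundaries of the cells, lifted to $\wt\Sigma$. Here a crossing path counts as a single side. Indeed, after any finite subdivision of the other edges, this sum is the evaluation of $\varrho^*c$ on a fundamental cycle, and we pass to the limit.

By \eqref{iso}, the annuli contribute $O(\varepsilon^{2/r})$. So it suffices to show that the quadrilaterals contribute $\vartheta\int_{X_0^\varepsilon}Q(\Phi)$, and then to let $\varepsilon$ tend to $0$.

\emph{The map $f$ near a smooth point.} Let $x$ be a relative coordinate centered at a point of $X_0^\varepsilon$. Horizontal sections satisfy $t^kv'=-A(x,t)v$, with $A$ holomorphic.

We use Sibuya's splitting theorem \cite[Theorem 26.2]{Wa}. It applies for $x$ near $0$, and $t$ near $0$ in a narrow sector around any given direction. It provides a holomorphic gauge transformation $P(x,t)$, bounded together with its inverse, that makes the system block diagonal. There is one block for each eigenvalue $\lambda$ of $A(0,0)$, and its coefficient is $\lambda+N_\lambda+O(|x|+|t|)$, with $N_\lambda$ nilpotent.

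Let $\Lambda$ be the corresponding diagonal matrix of eigenvalues. The transport from $x$ to $0$ equals
\[
P(0,t)\,\exp(t^{-k}x\Lambda)\,Z(x,t)\,P(x,t)^{-1},
\]
where $Z$ satisfies \eqref{gronwall} with $l=|x|$ and $\delta=|x|+|t|$. Consequently every point of $D$ lies in a disc $D'\subset D$ for which
\begin{equation}\label{flat}
d_{D'}\bigl(f(x),\,g\exp(n\zeta x\Lambda)\bigr)=O(|x|^{1+1/r}).
\end{equation}
Here $g=f(0)P(0,t_n(\zeta))$, and $d_{D'}$ is the pseudo-distance attached to $D'$.

\emph{Integration.} Parametrize each quadrilateral by a square, and subdivide it dyadically. Area is additive. On each small square, consider the ratio of the area of the image of its boundary to its Euclidean area. By \eqref{iso}, these ratios are uniformly bounded in $L^1(D_0)$, for each $D_0\Subset D$.

Let squares of side $\delta$ shrink to a given point. By \eqref{flat}, the image of the boundary of such a square is within $o(\delta)$, for $d_{D'}$, of the image of a Euclidean parallelogram under $x\mapsto g\exp(n\zeta x\Lambda)$. By \eqref{cont}, the two areas differ by $o(\delta^2)$ in $L^1_{\rm loc}(D')$. By Proposition \ref{cocycle} (iii) and additivity, the second area is $Q(\Lambda)\vartheta$ times the area of the parallelogram.

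Finitely many discs $D'$ cover $D_0$. So the ratios converge at every point, in $L^1(D_0)$, to $\vartheta$ times the density of $Q(\Phi)$. Dominated convergence completes the proof.
\end{proof}

\begin{corollary}\label{nopole}
In Lemma \ref{lattice}, we have $k=0$.
\end{corollary}

\begin{proof}
Suppose that $k>0$. By Lemma \ref{nilp}, Theorem \ref{bilinear} applies to both families. The two homomorphisms $\varrho_X$ and $\varrho_Y$ have the same trace. By Proposition \ref{cocycle} (iv), $\varrho_X^*c$ and $\varrho_Y^*c$ take the same value on a given fundamental class of $\Sigma$. But $X$ and $Y$ induce opposite orientations on $\Sigma$. Hence
\[
\int_{X_0}Q(\Phi_X)+\int_{Y_0}Q(\Phi_Y)=0 .
\]
So $\Phi_X$ and $\Phi_Y$ are both nilpotent, contrary to Lemma \ref{lattice} (ii).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{two}}

By Corollary \ref{nopole}, at each puncture $\nabla$ extends to an operator $E\to E\otimes\omega$ on a semistable model. Choose a smooth hermitian metric $m$ on this extension. Then $m^{-1}\nabla m$ is bounded away from the necks, and it is bounded by $C|dx/x|$ on the necks. Therefore
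\[
e_t(u(t))=O(L).
\]
For $\gamma\in\Gamma$, Proposition \ref{energy} gives
\[
e_{t_0}(u(\gamma t))=e_{\gamma t}(u(\gamma t))=e_t(u(t)).
\]

Fix $a\in\Pi$, and let $u_a(t)$ be the value of the character $u(t)$ at $a$. By {\bf E3}, the holomorphic functions $t\mapsto u_a(\gamma t)$, $\gamma\in\Gamma$, are locally uniformly bounded. So
\[
\varphi_a(t):=\log\max\Bigl(r,\ \sup_{\gamma\in\Gamma}|u_a(\gamma t)|\Bigr)
\]
defines a continuous subharmonic function on $T$. By {\bf E3} again, it is $O(L^{1/2})$ at the punctures. By {\bf(L)} it is constant. It equals $\log r$ on $I$, because $\Gamma$ preserves unitary characters.

Thus $|u_a(t)|\le r$ for all $a$ and $t$. Applied to the positive and negative powers of $a$, this shows that all eigenvalues of $\rho_t(a)$ have absolute value $1$. Hence $\ol{u_a(t)}=u_{a^{-1}}(t)$. The function $u_a$ is then both holomorphic and antiholomorphic, so it is constant. This proves Theorem \ref{two}, and with it Theorem \ref{main}. \qed

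\appendix

\section{An area cocycle}

\subsection{A Steinberg symbol}

Fix a disc $D\subset\C$ and a non-principal ultrafilter on the positive integers. Limits in $n$ are taken along this ultrafilter. Let $\cR$ be the ring of sequences $f=(f_n)_{n\gg0}$ of holomorphic functions on $D$ such that $\sup_D|f_n|\le e^{Cn}$ for some $C$. Two sequences are identified if they agree for large $n$.

By the compactness theorem for subharmonic functions \cite[\S3.2]{Ho}, the limit
\[
\val(f):=\lim\tfrac1n\log|f_n|
\]
is either a subharmonic function, with convergence in $L^1_{\rm loc}(D)$, or $-\infty$, with locally uniform convergence. Almost everywhere, we have
\[
\val(fg)=\val(f)+\val(g),\qquad \val(f+g)\le\max(\val(f),\val(g)).
\]
So the elements with $\val(f)=-\infty$ form a prime ideal, and $\val$ extends to the fraction field $\F$ of the quotient ring. This field contains $\C$.

For a polynomial over $\F$ in any number of indeterminates, define $\val$ as the maximum of $\val$ on its coefficients. On a countable subfield of $\F$, the map $f\mapsto\exp\val(f)(\zeta)$ is a non-archimedean absolute value for almost every $\zeta$. By Gauss's lemma, $\val$ therefore extends, with the same two properties, to any purely transcendental extension $\F'$ of $\F$.

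For $f\in\F'^\times$, the function $\val(f)$ is a difference of subharmonic functions. It lies in $L^3_{\rm loc}$, and its differential lies in $L^{3/2}_{\rm loc}$. Hence
\[
\eta\{f,g\}:=\val(f)\,d\val(g)-\val(g)\,d\val(f)
\]
belongs to the space $\mathcal L$ of locally integrable real $1$-forms on $D$. This expression is bimultiplicative in $(f,g)$.

At almost every point, two of the numbers $\val(f)$, $\val(1-f)$, $0$ are equal. The differential of a Sobolev function vanishes almost everywhere on its zero set. It follows that $\eta\{f,1-f\}=0$. By Matsumoto's theorem \cite[\S11]{Mi}, $\eta$ defines a homomorphism $K_2(\F')\to\mathcal L$.

For $a,b\in\C$, we have $\val(e^{n\zeta a})=\Re(\zeta a)$, and so
\begin{equation}\label{symb}
\eta\{e^{n\zeta a},e^{n\zeta b}\}=\Im(\bar ab)\,\vartheta,\qquad
\vartheta=\Im\zeta\;d\Re\zeta-\Re\zeta\;d\Im\zeta .
\end{equation}

\subsection{The cocycle}

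The group $\GL_r(\cR)$ carries the left invariant pseudo-distance
\[
d(g,g')=d_D(g,g'):=\lim\tfrac1n\log\sup_D\max\bigl(\|g_n^{-1}g'_n\|,\|g_n'^{-1}g_n\|\bigr).
\]
For $D_0\Subset D$, we denote by $\|\cdot\|_{D_0}$ the $L^1$-norm on $D_0$.

\begin{proposition}\label{cocycle}
There is a map $c:\GL_r(\cR)^3\to\mathcal L$, compatible with restriction to smaller discs, with the following properties.

{\rm(i)} It is an alternating, left invariant, homogeneous $2$-cocycle.

{\rm(ii)} We have $\|c(g_0,g_1,g_2)\|_{D_0}\le C\max_{i,j}d(g_i,g_j)^2$, where $C$ depends only on $r$, $D$ and $D_0$.

{\rm(iii)} Let $\Lambda$ be a diagonal complex matrix, let $p,q\in\C$, and put $g=\exp(n\zeta p\Lambda)$ and $g'=\exp(n\zeta q\Lambda)$. Then
\[
c(1,g,gg')-c(1,g',gg')=Q(\Lambda)\,\Im(\bar pq)\,\vartheta .
\]

{\rm(iv)} For a homomorphism $\varrho:\Pi\to\GL_r(\cR)$, the value $\langle\varrho^*c,[\Sigma]\rangle$ depends only on the function $\tr\varrho$.
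\end{proposition}

\begin{proof}
Embed $G=\GL_r$ in the stable group $\mathrm{SL}$ by $g\mapsto g\oplus(\det g)^{-1}$. Over any field, the Steinberg group $\mathrm{St}$ is a central extension of $\mathrm{SL}$ by $K_2$, functorial in the field \cite[\S5]{Mi}. Choose a lift to $\mathrm{St}(\Q(G))$ of the generic point of $G$. By functoriality, it defines a lift $s(a)$ of every matrix $a$ whose entries are algebraically independent over $\Q$.

Let $k_0,k_1,k_2$ be matrices of indeterminates over $\F$. For $g_0,g_1,g_2\in G(\F)$, put $a_i=g_ik_i$ and
\[
c_0(g_0,g_1,g_2):=\eta\bigl(s(a_0^{-1}a_1)\,s(a_1^{-1}a_2)\,s(a_0^{-1}a_2)^{-1}\bigr).
\]
This function is left invariant. To identify it, choose a set-theoretic lift $\sigma:G(\F)\to\mathrm{St}(\F)$, and define $z(g)\in K_2(\F(k_0,k_1))$ by
\[
s(k_0^{-1}gk_1)=z(g)\,s(k_0)^{-1}\sigma(g)\,s(k_1).
\]
The form $b(g)=\eta(z(g))$ is unchanged when the indeterminates are renamed. Hence
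\[
c_0(1,g,gg')=\eta\bigl(\sigma(g)\sigma(g')\sigma(gg')^{-1}\bigr)+b(g)+b(g')-b(gg').
\]
So $c_0$ is a cocycle, and its class is the image under $\eta$ of the class of the Steinberg extension. Let $c$ be the alternation of $c_0$, which has the same class, pulled back to $G(\cR)$. This gives (i). The construction commutes with restriction to smaller discs.

The element of $K_2$ in the definition of $c_0$ comes from a fixed element of $K_2(\Q(G^3))$. That element is a product of symbols $\{P,P'\}^{\pm1}$, where $P$ and $P'$ are non-zero polynomials in the entries of $a_0,a_1,a_2$. To prove (ii), we may assume that $g_0=1$ and $d(1,g_i)\le\delta$.

The function $\val(P(g_0k_0,g_1k_1,g_2k_2))$ is subharmonic and at most $\delta\deg P$. The substitution $k_i\mapsto g_i^{-1}k_i$ gives back $P$, and $\val(P)=0$. So this function is also at least $-\delta\deg P$. By the Riesz representation, its differential is $O(\delta)$ in $L^1(D_0)$. This proves (ii).

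The left side of (iii) is the value of $c$ on a cycle of the group. It equals the image under $\eta$ of the commutator of $\sigma(g)$ and $\sigma(g')$. For diagonal matrices of determinant one, this commutator is the product of the symbols of corresponding diagonal entries \cite[\S8]{Mi}. So (iii) follows from \eqref{symb}.

Finally, two representations over $\F$ with the same trace have conjugate semisimplifications. Conjugation acts trivially on homology. To prove (iv), it therefore suffices to know that a group of block triangular matrices with two blocks has the same rational homology as its block diagonal subgroup. Let $\mathfrak n$ be its unipotent radical. The central element $\mathrm{diag}(2,1)$ of the block diagonal subgroup acts by $2^j$ on $H_j(\mathfrak n,\Q)=\wedge^j_\Q\mathfrak n$. Hence all terms with $j>0$ in the Hochschild--Serre spectral sequence vanish.
\end{proof}

\subsection{The area of a loop}

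A closed polygon $\ell$ in $\GL_r(\cR)$ is a finite cyclic sequence of points. Its \emph{area} $\cA(\ell)\in\mathcal L$ is the value of $c$ on any simplicial $2$-chain with boundary $\ell$. By (i), the area is well defined, left invariant and additive. We have
\begin{equation}\label{iso}
\|\cA(\ell)\|_{D_0}\le C\,\mathrm{length}(\ell)^2 .
\end{equation}
This follows by L.~C.~Young's argument. In a polygon with $m\ge3$ vertices, some two consecutive sides have total length at most $2\,\mathrm{length}(\ell)/m$. Deleting their common vertex does not increase the length, and by (ii) it changes the area by $O(\mathrm{length}(\ell)^2/m^2)$. These errors are summable in $m$.

Suppose now that some sides of a polygon are replaced by Lipschitz paths. By \eqref{iso}, refining an inscribed polygon changes its area by at most $C$ times the sum of the squared lengths of the arcs that are subdivided. So the areas of inscribed polygons converge in $L^1_{\rm loc}(D)$ as the mesh tends to $0$. Their limit is the area of the loop. It is again additive, and it satisfies \eqref{iso}.

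Finally, let $\ell$ and $\ell'$ be $\lambda$-Lipschitz loops parametrized by $[0,1]$, at uniform distance at most $\varepsilon$, with $0<\varepsilon\le\lambda$. Then
\begin{equation}\label{cont}
\|\cA(\ell)-\cA(\ell')\|_{D_0}\le C\lambda\varepsilon .
\end{equation}
Indeed, inscribe in both loops the polygons with $m=\lceil\lambda/\varepsilon\rceil$ equally spaced vertices. This changes each area by $O(\lambda^2/m)$. The strip between the two polygons consists of $2m$ triangles of diameter at most $2\varepsilon$, and (ii) bounds their contribution.

\end{document}
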